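\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal{L}_\infty}
\newcommand{\cZ}{\mathcal{Z}_\infty}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}

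\begin{document}

\title{A phase transition for Littlewood roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pictures of the roots of all polynomials with coefficients $\pm1$ look solid near the unit circle and fractal farther inside. We prove that, off the real axis, the change takes place exactly at the radius $2^{-1/2}$. Beyond this radius, interior points are dense in the closure of the set of roots, and the limiting distribution of the roots is equivalent to area on that closure. Inside it the distribution is singular, and both the distribution and the set have local dimension $\log 2/\log(1/|z|)$. We also show that the boundary of the closure has zero area, and that the limiting distribution of the real roots has an almost everywhere positive density on $\{1/2<|x|<1\}$.
\end{abstract}

\maketitle

\noindent
A polynomial or a power series is called \textbf{Littlewood} if each of its coefficients is $-1$ or $+1$. We write $\cL$ for the family of Littlewood series, $\D$ for the open unit disk, and
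\[
\cZ=\big\{\alpha\in\D \,:\, f(\alpha)=0 \text{ for some } f\in\cL\big\}\,.
\]
This is the closure in $\D$ of the set of roots of Littlewood polynomials, and it lies in $\{|z|\ge 1/2\}$. By a theorem of Tiozzo~\cite{Tiozzo}, it is also the part inside $\D$ of Thurston's set of Galois conjugates of growth rates of unimodal maps.

The well-known heat maps of these roots (see~\cite{BCD} or~\cite[Figure~1]{MY}) show two kinds of behavior. There is a solid region around the unit circle, and there is a fractal region nearer to the origin. Bousch~\cite{Bousch88} accounted for part of the first by proving that $\cZ$ contains the annulus $\{2^{-1/4}\le|z|<1\}$. Michelen and Yakir~\cite{MY} recently explained the shapes seen in the second: near a simple root, the series which share a long prefix have roots forming a small copy of a dragon curve.

The full picture, however, is a superposition of exponentially many overlapping copies, and these results leave open what the superposition looks like. Where does $\cZ$ have interior points? What is its dimension elsewhere? Does the heat map have a density in the limit? In this paper we show that all three questions are governed by a single critical radius.

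\subsection*{Dragon curves and the critical radius}
The \textbf{dragon curve} at $z\in\D$ is the set $D_z=\{f(z):f\in\cL\}$, which is the attractor of the two maps $x\mapsto zx\pm1$. Its similarity dimension is
\[
s(z)=\frac{\log 2}{\log(1/|z|)}\,.
\]
For non-real $z$ this should be compared with $2$, and for real $z$ with $1$. The supercritical parameters are therefore
\[
\Omega=\big\{z\in\D\setminus\R \,:\, |z|>2^{-1/2}\big\}\qquad\text{and}\qquad \cI=\big\{x\in\R \,:\, \tfrac12<|x|<1\big\}\,.
\]
For $x\in\cI$ the dragon is the interval with endpoints $\pm(1-|x|)^{-1}$, and so $\cI\subset\cZ$.

\subsection*{The deterministic theorem}
Our first result describes the set of roots.

\begin{theorem}\label{thm:set}
The set $\cZ$ has the following properties.
\begin{enumerate}[\rm(i)]
\item Every point of $\cZ\cap\Omega$ is a limit of interior points of $\cZ$, and there are no interior points with $|z|\le 2^{-1/2}$. Thus
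\[
\overline{\Int\cZ}=\overline{\cZ\cap\Omega}\,.
\]
\item The boundary of $\cZ$ has zero area.
\item For every open set $U\subset\D\setminus\R$ which meets $\cZ$,
\[
\dim_{\rm H}(\cZ\cap U)=\sup_{z\in\cZ\cap U}\min\{2,s(z)\}\,.
\]
\end{enumerate}
\end{theorem}

\noindent
Part (i) is the counterpart for Littlewood roots of Bandt's conjecture~\cite{Bandt} on series with coefficients in $\{-1,0,1\}$, which was proved by Calegari, Koch and Walker~\cite{CKW}. The interior does reach the critical circle. Indeed, if $t\in(2^{-1/2},1)$ and $f\in\cL$ vanishes at $-t^2$, then the Littlewood series $(1+z)f(z^2)$ vanishes at $it$. To illustrate (iii), take the point $0.3719\,+\,0.5194\,i$ (approximately) of $\cZ$ studied in~\cite{CKW}. The dimension of $\cZ$ in a shrinking neighborhood of this point tends to a number close to $1.55$. We stress that the theorem does not assert that $\Omega\subset\cZ$.

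\subsection*{The limiting heat map}
Let $(\eps_k)$ be independent uniform signs, let $F(z)=\sum_{k\ge0}\eps_kz^k$, and define the \textbf{root measure} $\nu$ on $\D$ by
\[
\nu(A)=\E\,\#\{\alpha\in A \,:\, F(\alpha)=0\}\,,
\]
with roots counted with multiplicity. By Jensen's formula, the number of roots of a Littlewood polynomial or series in a fixed compact subset of $\D$ is bounded. Hurwitz's theorem then shows that the support of $\nu$ is $\cZ$, and that
\[
2^{-n-1}\sum_{P}\ \sum_{P(\alpha)=0}\delta_\alpha\xrightarrow{\ n\to\infty\ }\nu
\]
vaguely in $\D$, where $P$ runs over the Littlewood polynomials of degree $n$. In other words, $\nu$ is the measure that the heat maps approximate.

\begin{theorem}\label{thm:measure}
The root measure has the following properties.
\begin{enumerate}[\rm(i)]
\item Its restriction to $\Omega$ is mutually absolutely continuous with area on $\cZ\cap\Omega$.
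\item Its restriction to $\R$ is mutually absolutely continuous with length on $\cI$.
\item Its restriction to $\{|z|\le2^{-1/2}\}$ is singular with respect to area, and for $\nu$-almost every non-real $z$,
\[
\lim_{r\to0}\frac{\log\nu(\D(z,r))}{\log r}=\min\{2,s(z)\}\,.
\]
\end{enumerate}
\end{theorem}

\noindent
So $F$ has a root in a Borel set $A\subset\Omega$ with positive probability if and only if $A\cap\cZ$ has positive area. Together, the two theorems show that almost surely a non-real root of $F$ is an interior point of $\cZ$ precisely when its modulus exceeds $2^{-1/2}$.

\subsection*{From dragons to roots}
The law $\mu_z$ of $F(z)$ is the \textbf{Bernoulli convolution} with parameter $z$. Outside a set of parameters of Hausdorff dimension zero, its dimension and absolute continuity are known from the work of Hochman~\cite{Hochman1,Hochman2}, Shmerkin~\cite{Shmerkin}, and Shmerkin and Solomyak~\cite{SS}. A random root avoids this exceptional set. Moreover, given the first $n$ signs, a root $\alpha$ is distributed like a small copy of $\mu_\alpha$ at the scales between $|\alpha|^n$ and roughly $|\alpha|^{2n}$. In Sections~\ref{sec:BC}--\ref{sec:ac} we chain these ranges of scales together to obtain the dimension formulas and absolute continuity. For the remaining assertions we need dragons whose interior survives a change of the parameter.

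\begin{proposition}\label{prop:stable}
For Lebesgue almost every $z_0\in\Omega$ there is an open disk $U$ such that $U\subset D_z$ for all $z$ in a neighborhood of $z_0$.
\end{proposition}

\noindent
The result of~\cite{SS} gives dragons of positive area, which is not enough for this. In Section~\ref{sec:interior} we finish the proofs of both theorems assuming Proposition~\ref{prop:stable}, and the last two sections prove it. There we view the values $f(z)$ as curves over the parameter $z$. We first show that the slopes of the curves through a given point do not concentrate near any circle. We then use a discretized projection theorem to show that the set where the curves fail to equidistribute is empty.

\subsection*{Further related works}
Bousch~\cite{Bousch93} proved that $\cZ$ is connected and locally connected, and a hole in $\cZ$ was certified in~\cite{CKW}. Odlyzko and Poonen~\cite{OP} studied the analogous set for coefficients in $\{0,1\}$. For coefficients in $\{-h,\dots,h\}$, Kewarth~\cite{Kewarth} recently proved that the interior is dense off the real axis (see also Espigule~\cite{Espigule}) and that the boundary has zero area. Those sets are connectedness loci, and the proofs in~\cite{CKW,Kewarth} use plane topology to force two connected sets to meet. Membership in $\cZ$ means instead that $D_z$ contains the single point $0$, and our approach is measure-theoretic. Our last step, which finds interior disks at all small scales, is of the same kind as in~\cite{Kewarth}. For earlier results on the interior of $D_z$, see Solomyak and Xu~\cite{SX} and Hare and Sidorov~\cite{HS}; the latter cover all non-real $z$ with $|z|>2^{-1/4}$.

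From~\cite{MY} we take the linearization of a simple root, and the theorem that $F$ almost surely has no multiple roots. Several other ideas are borrowed. Lemma~\ref{lem:multiscale} is a perturbed form of the submultiplicativity argument of Peres and Solomyak~\cite{PSol}, used in the spirit of the local entropy averages of Hochman and Shmerkin~\cite{HoSh}. Splitting the signs by residue class in order to gain smoothness follows~\cite{Shmerkin,SS}. Claim~\ref{claim:rajchman} adapts an argument of Salem~\cite{Salem}, and Lemma~\ref{lem:below2} is a transversality estimate of the type used by Peres and Schlag~\cite{PSch}. The covering property~\eqref{eq:blender} is a recurrence condition as in Moreira and Yoccoz~\cite{MoYo}. The projection theorem is He's extension~\cite{He} of a theorem of Bourgain~\cite{Bourgain}.

\subsubsection*{Notation}
For a word $w\in\{-1,1\}^n$ we write $|w|=n$ and $P_w(z)=\sum_{j<n}w_jz^j$. A series has \emph{prefix} $w$ if it equals $P_w+z^nf$ for some $f\in\cL$. The open disk with center $z$ and radius $r$ is $\D(z,r)$. We put $d(z)=1$ for real $z$ and $d(z)=2$ otherwise, and identify $\R^2$ with $\C$. For a measure $\mu$, we denote by $\|\mu\|$ its total variation and by $\dim\mu$ the essential infimum of its lower local dimension. The number of closed cubes of the $\delta$-grid which meet a set $X$ is $\cN(X,\delta)$. It is comparable to the size of a maximal $\delta$-separated subset of $X$. The word \emph{circle} includes straight lines. Positive constants $C,c$ may change at each appearance and may depend on whatever has been fixed.

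\section{Bernoulli convolutions at a typical root}\label{sec:BC}
\noindent
We begin by checking that random roots avoid small sets of parameters.

\begin{claim}\label{claim:frostman}
The measure $\nu$ vanishes on every set of Hausdorff dimension zero.
\end{claim}
\begin{proof}
Fix $\rho<1$. It suffices to show that $\nu(\D(z,r))\le Cr^c$ for $1/4\le|z|\le\rho$ and small $r$. If $F$ has a root in $\D(z,r)$ then $|F(z)|\le Cr$, and the number of such roots is bounded. Choose $k$ with $\rho^k\le1/4$ and condition on the signs $\eps_j$ with $k\nmid j$. Two choices of the other signs which first differ at the index $ki$ give values of $F(z)$ at distance at least $|z|^{ki}\ge4^{-ki}$. The event $|F(z)|\le Cr$ therefore determines at least $c\log(1/r)$ signs.
\end{proof}

\noindent
For a non-empty set $H\subset\{0,\dots,k-1\}$, let $\mu_z^{k,H}$ be the law of $\sum\eps_jz^j$, where the sum is over those $j\ge0$ whose residue modulo $k$ lies in $H$. This is a self-similar measure with ratio $z^k$.

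\begin{fact}\label{fact:BC}
There is a set $\cE\subset\D$ of Hausdorff dimension zero such that, for all $z\in\D\setminus\cE$ and all $k\ge1$ with $d(z^k)=d(z)$,
\begin{enumerate}[\rm(a)]
\item $\dim\mu_z^{k,H}=\min\{d(z),|H|s(z)/k\}$ for every $H$;
\item there are $C,c>0$ with $|\widehat{\mu_{z^k}}(\xi)|\le C|\xi|^{-c}$ for all non-zero $\xi\in\R^{d(z)}$.
\end{enumerate}
\end{fact}

\noindent
For real $z$ these are~\cite[Theorem~1.8]{Hochman1} and the Erd\H{o}s--Kahane theorem~\cite[Proposition~2.3]{Shmerkin}. For non-real $z$, part (b) is proved in~\cite[Section~2]{SS}. Part (a) is Hochman's theorem~\cite{Hochman2} in the form~\cite[Theorem~3.1]{SS}, which requires that the minimal gap between the sums of length $n$ does not decay super-exponentially. For the full system this holds outside a set of dimension zero by~\cite[Proposition~3.2]{SS}. It passes to the subsystems because the gap is non-increasing in $n$. We enlarge $\cE$ so that it contains all algebraic points of $\D$.

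The next lemma says that a measure which looks like $\mu$ at every small scale inherits its dimension, with a power bound on the exceptional mass.

\begin{lemma}\label{lem:multiscale}
Let $\mu$ be a compactly supported probability measure on $\C$ with $\dim\mu\ge a$, and let $\eps>0$ and $A\ge1$. There is $b\in(0,1)$ with the following property. Suppose that, for every small enough $R>0$, the measure $\sigma$ is a finite convex combination of laws of random variables $p+qX+e$, where $X$ has law $\mu$, the numbers $p,q\in\C$ are constants, $R/A\le|q|\le R$ and $|e|\le bR$. Then there are $C,c>0$ such that
\[
\sigma\big\{x \,:\, \sigma(\D(x,r))>r^{a-\eps}\big\}\le Cr^c\qquad\text{for all }r\in(0,1)\,.
\]
\end{lemma}
\begin{proof}
For $\tau\in(0,1)$ put
\[
\Phi(\sigma,r)=\int\sigma(\D(x,r))^\tau\,d\sigma(x)\,,\qquad S(\sigma,r)=\sum_Q\sigma(Q)^{1+\tau}\,,
\]
where $Q$ runs over the half-open grid squares of side $r/2$. Clearly $S(\sigma,r)\le\Phi(\sigma,r)$. The inequalities of H\"older and Minkowski give $\Phi(\sigma,Tr)\le(CT^2)^\tau S(\sigma,r)$ for $T\ge1$, with $C$ absolute.

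Write $\sigma=\sum_i\pi_i\sigma_i$ as in the hypothesis. By Jensen's inequality,
\[
\sigma(Q)^{1+\tau}\le\Big(\sum_{j:\,\sigma_j(Q)>0}\pi_j\Big)^\tau\sum_i\pi_i\sigma_i(Q)^{1+\tau}\,.
\]
The supports of the $\sigma_j$ have diameter at most $CR$. So if $Q$ has side $bR/2$ and $\sigma_i(Q)>0$, the sum in parentheses is at most $\sigma(\D(x,CR))$ for every $x$ in the support of $\sigma_i$. Also $\Phi(\sigma_i,bR)\le\Phi(\mu,3Ab)$. Summing over $Q$, we obtain
\[
S(\sigma,bR)\le\Phi(\sigma,CR)\,\Phi(\mu,3Ab)\le C_1^\tau\,\Phi(\mu,b)\,S(\sigma,R)\,,
\]
where $C_1$ depends only on $\mu$ and $A$. By Fatou's lemma we can fix $b$ so small that
\[
\log C_1+\int\log\mu(\D(x,b))\,d\mu(x)<(a-\eps/2)\log b\,.
\]
The integral is the limit of $\tau^{-1}\log\Phi(\mu,b)$ as $\tau\to0$, so we can then fix $\tau$ with $C_1^\tau\Phi(\mu,b)\le b^{(a-\eps/2)\tau}$. Iterating gives $\Phi(\sigma,r)\le Cr^{(a-\eps/2)\tau}$, and Markov's inequality finishes the proof.
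\end{proof}

\begin{lemma}\label{lem:holder}
Let $z\in(\Omega\cup\cI)\setminus\cE$ and $d=d(z)$. There is $k\ge3$ with $d(z^k)=d$ such that $\mu_z^{k,\{1,\dots,k-1\}}$ is absolutely continuous on $\R^d$. Furthermore, $\mu_z$ is absolutely continuous on $\R^d$, and there are $C,\gamma>0$ such that
\begin{equation}\label{eq:holder}
\|\mu_z(\cdot+y)-\mu_z\|\le C|y|^\gamma\qquad\text{for all }y\in\R^d\,.
\end{equation}
\end{lemma}
\begin{proof}
Two consecutive powers of a non-real number cannot both be real, so we can choose $k$ with $d(z^k)=d$ and $(1-2/k)s(z)>d$. Put $\sigma=\mu_z^{k,\{2,\dots,k-1\}}$ and $\sigma'=\mu_z^{k,\{1\}}$. By Fact~\ref{fact:BC}, $\dim\sigma=d$ and $|\widehat{\sigma'}(\xi)|\le C|\xi|^{-\eps}$ for some $\eps\in(0,1)$. As $\sigma$ is self-similar, Lemma~\ref{lem:multiscale} applies with $\mu=\sigma$ and $e=0$. For each small $r$ we may thus write $\sigma=\sigma_1+\sigma_2$, where $\|\sigma_2\|\le Cr^c$ and $\sigma_1(\D(x,r))\le Cr^{d-\eps}$ for all $x$.

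Let $\psi_r=r^{-d}\psi(\cdot/r)$ be a Littlewood--Paley kernel, with $\psi$ a Schwartz function and $\widehat\psi$ supported in $\{1/2\le|\xi|\le2\}$. Then $\|\sigma_1*\psi_r\|_\infty\le Cr^{-\eps}$ and $\|\sigma_1*\psi_r\|_1\le C$, so Plancherel's theorem gives
\[
\|\sigma'*\sigma_1*\psi_r\|_2\le Cr^{\eps}\|\sigma_1*\psi_r\|_2\le Cr^{\eps/2}\,.
\]
The same bound holds in $L^1$, since the measures have compact support and $\psi$ decays rapidly. Hence $\|\sigma'*\sigma*\psi_r\|_1\le Cr^\gamma$ for some $\gamma\in(0,1)$. Summing over dyadic $r$ shows that $\sigma'*\sigma$ has a density which is $\gamma$-H\"older in the $L^1$ norm. This property is preserved by convolution with $\mu_{z^k}$, and the result of that convolution is $\mu_z$.
\end{proof}

\section{Local dimension}\label{sec:dim}
\noindent
We will follow one root at a time, using the following device.

\begin{definition}
A \emph{chart} is a pair $(w,U)$ consisting of a word $w$ and an open disk $U$ such that
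\begin{itemize}
\item $\overline U\subset\D$, $\sup_U|z|^2<\inf_U|z|$, and $U$ is either disjoint from $\R$ or centered on $\R$;
\item for some $a\ne0$, every $G\in\cL$ with prefix $w$ has a root in $U$ and satisfies $|G'-a|\le|a|/2$ on $U$.
\end{itemize}
\end{definition}

\noindent
In a chart we have $|G(z)-G(z')|\ge|a||z-z'|/2$ on $U$. The root, which we call $\alpha(G)$, is therefore unique, and it is real if $U$ is centered on $\R$. Let $\sigma_{w,U}$ be the law of $\alpha(F)$ given that $F$ has prefix $w$. Then $\sigma_{w,U}\le2^{|w|}\nu$.

By Rouch\'e's theorem, every simple root of every Littlewood series arises from a chart whose disk is arbitrarily small and has rational center and radius. Almost surely all roots of $F$ are simple~\cite[Theorem~2]{MY}, and there are countably many such charts. Consequently, for an open set $V$ and a Borel set $A\subset V$,
\begin{equation}\label{eq:charts}
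\nu(A)=0\quad\Longleftrightarrow\quad\sigma_{w,U}(A)=0\ \text{ for every chart with }U\subset V\,.
\end{equation}
The next claim is the computation behind~\cite[Theorem~1]{MY}, with an explicit error term.

\begin{claim}\label{claim:linear}
Fix a chart $(w,U)$. Let $v$ be a word of length $n$ extending $w$, let $G_0=P_v+z^nf_0$ and $G=P_v+z^nf$ with $f_0,f\in\cL$, and put $\zeta=\alpha(G_0)$. Then, with a constant depending only on the chart,
\[
\alpha(G)=\zeta-\frac{\zeta^n}{G_0'(\zeta)}\big(f(\zeta)-f_0(\zeta)\big)+O\big(n|\zeta|^{2n}\big)\,.
\]
\end{claim}
\begin{proof}
We have $G(\zeta)=\zeta^n(f(\zeta)-f_0(\zeta))$, and so $|\alpha(G)-\zeta|\le C|\zeta|^n$. Taylor's formula gives $0=G(\zeta)+G'(\zeta)(\alpha(G)-\zeta)+O(|\zeta|^{2n})$. It remains to note that $G'(\zeta)=G_0'(\zeta)+O(n|\zeta|^n)$.
\end{proof}

\begin{claim}\label{claim:upper}
For $0<\rho<1$ we have $\dim_{\rm H}(\cZ\cap\{|z|\le\rho\})\le s(\rho)$. In particular, $\cZ\cap\{|z|\le2^{-1/2}\}$ has zero area.
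\end{claim}
\begin{proof}
Let $\alpha$ be a root of $G\in\cL$ of multiplicity $j+1$ with $|\alpha|\le\rho$, and let $v$ be the prefix of $G$ of length $n$. On $\D(\alpha,1/n)$ we have $|G^{(j)}-P_v^{(j)}|\le Cn^j\rho^n$. Since $\alpha$ is a simple root of $G^{(j)}$, Rouch\'e's theorem shows that for all large $n$ it lies within $n^{j+1}\rho^n$ of a root of $P_v^{(j)}$. For given $j$ and $n>j$ there are at most $n2^n$ such roots, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}(iii)]
Singularity follows from Claim~\ref{claim:upper}. At a simple root $\alpha$ of a Littlewood series, Claim~\ref{claim:linear} gives $\nu(\D(\alpha,C|\alpha|^n))\ge2^{-n}$ for large $n$. So the upper local dimension of $\nu$ is almost everywhere at most $s$. As for any locally finite planar measure, it is also almost everywhere at most $2$.

For the lower bound, fix a non-real $z_0\in\D\setminus\cE$ and $\eps>0$. Let $b$ be given by Lemma~\ref{lem:multiscale} for $\mu=\mu_{z_0}$, $a=\min\{2,s(z_0)\}$ and $A=7$. Let $V$ be a small disk around $z_0$ and let $(w,U)$ be a chart with $U\subset V$. For each word $v$ extending $w$, choose a series $G_v$ with prefix $v$, and put
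\[
\zeta_v=\alpha(G_v)\,,\qquad q_v=-\zeta_v^{|v|}/G_v'(\zeta_v)\,.
\]
If $v$ is long and $v'$ extends it by one sign, then $|q_{v'}|\ge|q_v|/7$. Indeed, $|\zeta_{v'}|\ge1/2$, the two derivatives differ by a factor of at most $3$, and $(\zeta_{v'}/\zeta_v)^{|v|}\to1$ by Claim~\ref{claim:linear}.

Given a small $R$, reveal the signs until the first $v$ with $|q_v|\le R$. Then $|q_v|\ge R/7$. By Claim~\ref{claim:linear}, conditionally on $v$ we have
\[
\alpha(F)=p_v+q_vf(z_0)+e\,,\qquad|e|\le C_2R\,|\zeta_v-z_0|+o(R)\,,
\]
where $p_v$ is a constant, $f$ is a uniformly random Littlewood series, and $C_2$ depends only on $z_0$. If the radius of $V$ is less than $b/(2C_2)$, then Lemma~\ref{lem:multiscale} applies to $\sigma=\sigma_{w,U}$. By the Borel--Cantelli lemma along dyadic radii, $\dim\sigma\ge a-\eps$.

Since $\sigma\ll\nu$, the ratio $\sigma(\D(z,r))/\nu(\D(z,r))$ has a finite positive limit at $\sigma$-almost every $z$. In view of~\eqref{eq:charts}, the lower local dimension of $\nu$ is at least $a-\eps$ at $\nu$-almost every point of $V$. We may also assume that $s$ varies by at most $\eps$ on $V$. Countably many such disks cover $\D\setminus(\R\cup\cE)$, and $\nu(\cE)=0$ by Claim~\ref{claim:frostman}. Letting $\eps\to0$ completes the proof.
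\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:set}(iii)]
The upper bound is Claim~\ref{claim:upper}. Every neighborhood of a point of $\cZ\cap U$ has positive $\nu$-measure, so the lower bound follows from Theorem~\ref{thm:measure}(iii), the mass distribution principle and the continuity of $s$.
\end{proof}

\section{Absolute continuity}\label{sec:ac}
\noindent
Let $d\in\{1,2\}$. We call a compact set $K\subset\D\cap\R^d$ \emph{$d$-regular} if~\eqref{eq:holder} holds for all $z\in K$ with the same $C$ and $\gamma$. In that case $\mu_z$ is absolutely continuous on $\R^d$, and hence $d(z)=d$, for all $z\in K$. For fixed $C$ and $\gamma$, condition~\eqref{eq:holder} is closed in $z$, because total variation is lower semicontinuous under weak convergence. By Lemma~\ref{lem:holder}, countably many $2$-regular sets cover $\Omega\setminus\cE$, and countably many $1$-regular sets cover $\cI\setminus\cE$.

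\begin{lemma}\label{lem:transfer}
Let $K$ be $d$-regular.
\begin{enumerate}[\rm(a)]
\item The restriction of $\nu$ to $K$ is absolutely continuous with respect to Lebesgue measure on $\R^d$.
\item If some Lebesgue density point of $K\subset\R^d$ is a simple root of a Littlewood series, then $\nu(K)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a chart $(w,U)$, with $U$ centered on $\R$ if $d=1$ and disjoint from $\R$ if $d=2$. We condition on the prefix $w$ throughout and write $\alpha=\alpha(F)$. Put $\rho=\sup_U|z|$, choose $\theta$ with $\rho^2<\theta<\inf_U|z|$, and let $r_n=\theta^n$. Let $Y$ be uniform on the unit ball of $\R^d$ and independent of $F$. We will compare the successive smoothings $\alpha+r_nY$ of the root.

Call a word $v$ of length $n$ extending $w$ \emph{active} if there is a series $G_0=P_v+z^nf_0$ whose root $\zeta=\alpha(G_0)$ lies within $r_n$ of a point $\zeta'\in K$. Let $A_n$ be the event that the prefix of $F$ of length $n$ is active. These events decrease with $n$, and $A_n$ contains the event $\{\dist(\alpha,K)\le r_n\}$.

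For an active word and $G_0,\zeta,\zeta'$ as above, define the similarity
\[
S_v(x)=\zeta-\frac{\zeta^n}{G_0'(\zeta)}\big(x-f_0(\zeta)\big)\,.
\]
We claim that
\begin{equation}\label{eq:TV}
\big\|\P(\alpha+rY\in\cdot\mid v)-\mu_{\zeta'}\circ S_v^{-1}\big\|\le Ce^{-cn}\qquad\text{for }r\in\{r_n,r_{n+1}\}\,.
\end{equation}
Indeed, if $F=P_v+z^nf$, then Claim~\ref{claim:linear} gives $\alpha=S_v(f(\zeta'))+O(n\rho^{2n}+\rho^nr_n)$. Translating $rY$ by $y$ changes its law by at most $C|y|/r$ in total variation. So replacing $\alpha$ with $S_v(f(\zeta'))$ costs at most $C(n\rho^{2n}\theta^{-n}+\rho^n)$. By~\eqref{eq:holder} at $\zeta'$, removing the term $rY$ then costs at most $C(\theta/|\zeta|)^{\gamma n}$. Both are exponentially small, which proves~\eqref{eq:TV}.

To prove (a), consider the absolutely continuous measures $\tau_n=\P(\alpha+r_nY\in\cdot\,,\,A_n)$. By~\eqref{eq:TV},
\[
\|\tau_{n+1}-\tau_n\|\le\P(A_n\setminus A_{n+1})+Ce^{-cn}\,.
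\]
The right-hand side is summable, so $\tau_n$ converges in total variation to an absolutely continuous measure. The limit must be $\P(\alpha\in\cdot\,,\,\bigcap_nA_n)$, which dominates the restriction of $\sigma_{w,U}$ to $K$. Charts of the other type give no mass to $K$, so (a) follows from~\eqref{eq:charts}.

To prove (b), let the density point $\zeta$ be a simple root of $G_0$, and choose the chart so that $\zeta=\alpha(G_0)$. Let $v$ be the prefix of $G_0$ of a large length $m$, and put $p_n=\P(\alpha+r_nY\in K\mid v)$ for $n\ge m$. Outside $A_n$, neither $\alpha+r_nY$ nor $\alpha+r_{n+1}Y$ can lie in $K$. Thus~\eqref{eq:TV} gives $|p_{n+1}-p_n|\le Ce^{-cn}$. Since $K$ is closed, another use of~\eqref{eq:TV}, with $\zeta'=\zeta$, gives
\[
\P(\alpha\in K\mid v)\ge\lim_{n\to\infty}p_n\ge\mu_\zeta(S_v^{-1}K)-Ce^{-cm}\,.
\]
The map $S_v$ has ratio comparable to $|\zeta|^m$ and sends $D_\zeta$ into $\D(\zeta,C|\zeta|^m)$. As $\zeta$ is a density point, the Lebesgue measure of $D_\zeta\setminus S_v^{-1}K$ tends to $0$ as $m\to\infty$. Since $\mu_\zeta$ is absolutely continuous, $\mu_\zeta(S_v^{-1}K)\to1$, and so $\nu(K)>0$.
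\end{proof}

\section{Interior points}\label{sec:interior}
\noindent
In this section we take Proposition~\ref{prop:stable} for granted and complete the proofs of the two theorems. Let $\mathcal{S}\subset\cZ$ be the set of simple roots of Littlewood series.

\begin{lemma}\label{lem:porous}
Almost every point of $\cZ\cap\Omega$, with respect to area, lies in the interior of $\mathcal S$. Almost every point of $\cI$, with respect to length, lies in $\mathcal S$.
\end{lemma}
\begin{proof}
Let $\alpha\in\cZ\cap\Omega$ satisfy the conclusion of Proposition~\ref{prop:stable} with a disk $U$. Let $G\in\cL$ vanish at $\alpha$ to order $k\ge1$. Write $G=Q_n+z^nf_n$ with $\deg Q_n<n$, and put
\[
\psi_n(z)=-z^{-n}Q_n(z)=f_n(z)-z^{-n}G(z)\,,\qquad r_n=|\alpha|^{n/k}\,.
\]
Along a subsequence, $\psi_n(\alpha+r_nt)$ converges locally uniformly in $t\in\C$ to a polynomial $a-bt^k$, where $a=\lim f_n(\alpha)$ and $b\neq0$. Choose a closed disk $\Delta$, not containing $0$, which this polynomial maps into $U$. For large $n$ in the subsequence and every $\zeta\in\alpha+r_n\Delta$, we then have
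\[
\psi_n(\zeta)\in U\subset D_\zeta\qquad\text{and}\qquad|\psi_n'(\zeta)|\ge c/r_n\,.
\]
Hence $\psi_n(\zeta)=f(\zeta)$ for some $f\in\cL$, and $\zeta$ is a root of the Littlewood series $Q_n+z^nf=z^n(f-\psi_n)$. The root is simple because $f'(\zeta)$ is bounded. We have shown that $\alpha+r_n\Delta\subset\mathcal S$ for infinitely many $n$, so $\alpha$ is not a density point of $(\cZ\cap\Omega)\setminus\Int\mathcal S$. By Lebesgue's density theorem this set has zero area.

Now let $\alpha\in\cI$, and discard the countably many roots of eventually periodic series. The terms of the sum $G(\alpha)$ then change sign infinitely often, so $|f_n(\alpha)|\le(1-|\alpha|)^{-1}-2|\alpha|$ for infinitely many $n$. We can therefore arrange that $a$ is an interior point of the interval $D_\alpha$. The same argument now works on the real line, with $U$ a short interval around $a$ and $\Delta$ a short interval near $0$.
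\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}(i) and (ii)]
By Claim~\ref{claim:frostman} and Lemma~\ref{lem:transfer}(a), $\nu$ is absolutely continuous with respect to area on $\Omega$ and with respect to length on $\cI$. It is carried by $\cZ$ and has no atoms at $\pm1/2$. Conversely, a Borel subset of $\cZ\cap\Omega$ or of $\cI$ with positive Lebesgue measure contains a regular compact set $K$ of positive Lebesgue measure. By Lemma~\ref{lem:porous}, some density point of $K$ lies in $\mathcal S$, and Lemma~\ref{lem:transfer}(b) gives $\nu(K)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:set}(i) and (ii)]
The set $\cZ$ is closed in $\D$, so (ii) follows from Lemma~\ref{lem:porous} and Claim~\ref{claim:upper}. The same claim rules out interior points with $|z|\le2^{-1/2}$. A disk in $\Omega$ centered at a point of $\cZ$ has positive $\nu$-measure, so by Theorem~\ref{thm:measure}(i) it meets $\cZ$ in positive area. By (ii), it contains an interior point.
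\end{proof}

\section{Slopes avoid circles}\label{sec:slopes}
\noindent
The rest of the paper proves Proposition~\ref{prop:stable}. The goal of this section is the counting estimate in Lemma~\ref{lem:slopes}, which we derive from the following qualitative statement.

\begin{lemma}\label{lem:circles}
Let $z\in\Omega\setminus\cE$, and let $\omega_x$ be the conditional law of $F'(z)$ given $F(z)=x$. For $\mu_z$-almost every $x$, the measure $\omega_x$ gives zero mass to every circle.
\end{lemma}

\noindent
The proof uses a rationality theorem of Cantor~\cite{Cantor}, which extends results of Pisot and Salem: if a power series with integer coefficients agrees near $0$ with a quotient of two bounded analytic functions on $\D$, then it is a rational function.

\begin{claim}\label{claim:rajchman}
If $\lambda\in\D$ is non-real and transcendental, then
\[
\Psi(\xi,\eta)=\prod_{j\ge0}\big|\cos\Re\big((\xi+j\eta)\lambda^j\big)\big|\longrightarrow0\qquad\text{as }(\xi,\eta)\to\infty\text{ in }\C^2\,.
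\]
\end{claim}
\begin{proof}
The linear map $S(\xi,\eta)=(\lambda(\xi+\eta),\lambda\eta)$ satisfies $S^j(\xi,\eta)=(\lambda^j(\xi+j\eta),\lambda^j\eta)$ for all integers $j$. Suppose that $\Psi(v_n)\ge c>0$ with $v_n\to\infty$. Let $j_n$ be the first $j\ge 0$ with $|S^jv_n|\le1$. Then $j_n\to\infty$, and a subsequence of $S^{j_n}v_n$ converges to some $(\xi,\eta)\ne0$. Passing to the limit in finite subproducts gives
\[
\prod_{j\ge1}|\cos\pi b_j|\ge c\,,\qquad\text{where }b_j=\pi^{-1}\Re\big((\xi-j\eta)\lambda^{-j}\big)\,.
\]
Thus $b_j=k_j+e_j$ with integers $k_j$ and $\sum e_j^2<\infty$. The series $\sum b_jx^j$ is a rational function, and it has a pole at $\lambda$ because $\lambda\ne\bar\lambda$. The series $\sum e_jx^j$ lies in the Hardy space $H^2$, so it is a quotient of bounded analytic functions. By Cantor's theorem $\sum k_jx^j$ is rational. It has integer coefficients and a pole at $\lambda$, so $\lambda$ is algebraic, a contradiction.
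\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:circles}]
We first show that $\omega_x$ has no atoms. Take $k$ from Lemma~\ref{lem:holder} and write $F=F_1+F_2$, where $F_2$ consists of the terms whose degree is divisible by $k$. Then $F_1(z)$ has a density $g$. For $\eta\in\C$ define the complex measure
\[
m_\eta(A)=\E\big[e^{i\Re(\eta F'(z))}\mathbf 1_{\{F(z)\in A\}}\big]\,,
\]
and define $m_{1,\eta}$ and $m_{2,\eta}$ in the same way from $F_1$ and $F_2$. Then $m_\eta=m_{1,\eta}*m_{2,\eta}$, and $m_{1,\eta}$ has a density bounded in modulus by $g$. The Fourier transform of $m_{2,\eta}$ has modulus $\Psi(\cdot,k\eta/z)$, with $\lambda=z^k$. We split $m_{1,\eta}$ according to whether $g>T$. Applying the Cauchy--Schwarz inequality and Plancherel's theorem to the bounded part, and recalling that all supports are bounded, we get
\[
\int|\widehat{\omega_x}(\eta)|\,d\mu_z(x)=\|m_\eta\|\le\int_{\{g>T\}}g+C\sqrt T\,\sup_{\xi}\Psi(\xi,k\eta/z)\,.
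\]
Since $T$ is arbitrary, Claim~\ref{claim:rajchman} shows that the left-hand side tends to $0$ as $\eta\to\infty$. By Wiener's lemma, $\omega_x$ has no atoms for almost every $x$.

Now write $F(\zeta)=\eps_0+\zeta\widetilde F(\zeta)$, so that $\widetilde F$ is obtained by shifting the signs, and $F'(z)=\widetilde F(z)+z\widetilde F'(z)$. Conditioning on $(F(z),\eps_0)$ is the same as conditioning on $(\widetilde F(z),\eps_0)$. So the law of $F'(z)$ given $(F(z),\eps_0)$ is the image of $\omega_{\widetilde F(z)}$ under the similarity $y\mapsto\widetilde F(z)+zy$. Because $\eps_0$ takes only two values, this law is almost surely absolutely continuous with respect to $\omega_{F(z)}$. The similarity therefore maps circles of positive $\omega_{\widetilde F(z)}$-mass to circles of positive $\omega_{F(z)}$-mass.

Consider the event that $F'(z)$ lies on a circle of positive $\omega_{F(z)}$-mass. A measure without atoms charges only countably many circles, and gives no mass to their intersection points. So the circle is almost surely unique when it exists, and both the event and the circle are measurable by the Lusin--Novikov theorem. Up to a null set, if the event holds for $\widetilde F$ then it holds for $F$. By ergodicity of the shift it has probability $0$ or $1$.

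Suppose that the probability is $1$. Let $\Theta(F)\in\C$ be the square of a unit tangent vector to the circle at $F'(z)$. Then $\Theta(F)=(z/|z|)^2\,\Theta(\widetilde F)$ almost surely. The shift is mixing, so it has no eigenvalue other than $1$, and $z$ must be real. This contradiction shows that the probability is $0$, as required.
\end{proof}

\noindent
We now fix a point $z_*\in\Omega\setminus\cE$ and a number $\rho\in(|z_*|,1)$. Put $R=(1-\rho)^{-1}$ and $B=\{|x|\le R\}$, so that $zB\pm1\subset B$ whenever $|z|\le\rho$. For a word $w$ define
\[
y_w(z,x)=\frac{x-P_w(z)}{z^{|w|}}\,,\qquad a_w(z,x)=P_w'(z)+|w|\,z^{|w|-1}y_w(z,x)\,.
\]
Thus $y=y_w(z,x)$ is the value for which the curve $\zeta\mapsto P_w(\zeta)+\zeta^{|w|}y$ passes through $(z,x)$, and $a_w(z,x)$ is the slope of that curve there. Omitting $z$ from the notation, we have
\begin{equation}\label{eq:cocycle}
y_{uv}(x)=y_v(y_u(x))\,,\qquad a_{uv}(x)=a_u(x)+z^{|u|}a_v(y_u(x))\,.
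\end{equation}
If $y_w(x)\in B$, then $y_u(x)\in B$ for every prefix $u$ of $w$. Since $a_w=y_w$ for words of length one, \eqref{eq:cocycle} then gives $|a_w(x)|\le R^2$.

By discarding some words, we can make Lemma~\ref{lem:circles} uniform in $x$ and stable in $z$.

\begin{claim}\label{claim:W}
There are $\ell\ge1$, a non-empty set $W\subset\{-1,1\}^\ell$ and an open disk $V\subset\Omega\cap\D(0,\rho)$ containing $z_*$ with the following property. Put $M=M(z)=|W||z|^{2\ell}$. For all $z\in V$, all $x\in\C$ and all circles $\Gamma$,
\begin{equation}\label{eq:onestep}
\#\big\{w\in W \,:\, y_w(x)\in B,\ \dist(a_w(x),\Gamma)\le2R^2|z|^\ell\big\}\le M/2\,.
\end{equation}
\end{claim}
\begin{proof}
We first work at $z=z_*$. Define
\[
q_\ell(x)=|z|^{-2\ell}\sup_\Gamma\P\big(|F(z)-x|\le6R|z|^\ell,\ \dist(F'(z),\Gamma)\le1/\ell\big)\,.
\]
For $\mu_z$-almost every $x$, differentiation of measures shows that $\P(|F(z)-x|\le r)=O(r^2)$, and that the law of $F'(z)$ given $|F(z)-x|\le r$ converges weakly to $\omega_x$ as $r\to0$. On the Riemann sphere, every sequence of circles has a subsequence which converges to a circle or a point. So Lemma~\ref{lem:circles} implies that $q_\ell(x)\to0$ for $\mu_z$-almost every $x$.

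Let $W$ consist of the prefixes of length $\ell$ of those $f\in\cL$ for which $q_\ell(f(z))\le1/8$. For large $\ell$ we have $|W|\ge2^{\ell-1}$. Given $x$ and $\Gamma$, consider the words $w\in W$ with
\[
|y_w(x)|\le2R\qquad\text{and}\qquad\dist(a_w(x),\Gamma)\le3R^2|z|^\ell\,.
\]
If there is such a word, let $f$ be a series which witnesses its membership in $W$. Every series $G$ having any of these words as a prefix satisfies $|G(z)-f(z)|\le6R|z|^\ell$ and $\dist(G'(z),\Gamma)\le C\ell|z|^\ell\le1/\ell$. So there are at most $2^\ell|z|^{2\ell}/8\le M(z_*)/4$ such words. Only points $x\in B$ matter in~\eqref{eq:onestep}, and $W$ is finite. By uniform continuity, \eqref{eq:onestep} holds for all $z$ near $z_*$.
\end{proof}

\noindent
From now on $\ell$, $W$ and $V$ are fixed, and $W^n$ denotes the set of concatenations of $n$ blocks from $W$. For $z\in V$ put
\[
\lambda=z^\ell\,,\qquad\delta_n=|\lambda|^n\,,\qquad N_n=\max_{x\in\C}\#\{w\in W^n : y_w(x)\in B\}\,.
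\]
By~\eqref{eq:cocycle} the sequence $N_n$ is submultiplicative, so $\Lambda=\lim N_n^{1/n}=\inf N_n^{1/n}$ exists. Averaging over $x\in B$ gives $N_n\ge M^n$. The left-hand side of~\eqref{eq:onestep} is positive for some $x$ and $\Gamma$, so
\[
\Lambda\ge M\ge2\,.
\]
Covering a disk by translates of $B$ shows that, for $A\ge1$, at most $CA^2N_n$ words $w\in W^n$ have $|y_w(x)|\le A$.

\begin{lemma}\label{lem:slopes}
Let $\kappa=1/\ell$. For all $z\in V$, $x\in\C$, $n\ge1$, $A\ge1$, $r\ge n\delta_n$ and all circles $\Gamma$,
\[
\#\big\{w\in W^n \,:\, |y_w(x)|\le A,\ \dist(P_w'(z),\Gamma)\le r\big\}\le CA^2r^\kappa\max_{0\le k\le n}\Lambda^kN_{n-k}\,.
\]
\end{lemma}
\begin{proof}
At the cost of the factor $CA^2$ we may replace the condition $|y_w(x)|\le A$ by $y_w(x)\in B$. Then $|a_w(x)-P_w'(z)|\le Cn\delta_n$, so $\dist(a_w(x),\Gamma)\le C_3r$ for some $C_3\ge1$. We may assume that $C_3r\le1$. Let $k\le n$ be the largest integer with $\delta_k\ge C_3r$, and let $u_j$ consist of the first $j$ blocks of $w$. By~\eqref{eq:cocycle},
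\[
\dist(a_{u_j}(x),\Gamma)\le C_3r+R^2\delta_j\le2R^2\delta_j\qquad\text{for }j\le k\,.
\]
Given $u_{j-1}$, this says that the $j$th block is counted in~\eqref{eq:onestep} for the point $y_{u_{j-1}}(x)$ and the circle $\lambda^{1-j}(\Gamma-a_{u_{j-1}}(x))$. So there are at most $(M/2)^kN_{n-k}$ possible words. Finally $M\le\Lambda$, and $2^{-k}\le\delta_k^{\kappa}\le Cr^\kappa$.
\end{proof}

\section{Stable interior of dragon curves}\label{sec:stable}
\noindent
For $z\in V$ consider the operator
\[
L_z\varphi(x)=M^{-1}\sum_{w\in W}\varphi(y_w(z,x))\,.
\]
It preserves integrals, and it preserves the class of functions supported in $B$. If $\varphi$ is the density of a random variable $Y$, then $L_z^n\varphi$ is the density of $P_w(z)+\lambda^nY$, with $w$ uniform in $W^n$ and independent of $Y$. The key step is the following local limit theorem.

\begin{lemma}\label{lem:LLT}
Let $\varphi$ be a smooth probability density supported in $B$. For almost every $z\in V$, the functions $L_z^n\varphi$ converge uniformly as $n\to\infty$.
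\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Countably many of the disks $V$ cover $\Omega\setminus\cE$, so it is enough to treat almost every $z\in V$. For each open disk $U\subset B$ with rational center and radius, fix a smooth probability density $\varphi_U$ supported in $U$. For almost every $z$, Lemma~\ref{lem:LLT} applies to all the $\varphi_U$. The limit $g$ is a continuous probability density. It does not depend on $U$, since the weak limit of the laws of $P_w(z)+\lambda^nY$ does not depend on $Y$.

Choose $U$ with $\overline U\subset\{g>0\}$. For some $n$ we have $L_z^n\varphi_U>0$ on $\overline U$, and hence
\begin{equation}\label{eq:blender}
\overline U\subset\bigcup_{w\in W^n}\big(P_w(z)+z^{\ell n}U\big)\,.
\end{equation}
By compactness, \eqref{eq:blender} remains true for all nearby parameters. For any such parameter, iterating~\eqref{eq:blender} expresses each point of $U$ as the value of a Littlewood series.
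\end{proof}

\subsection*{An incidence estimate}
For real two-dimensional subspaces $\Pi,\Pi'$ of $\R^4$, let $d_\angle(\Pi,\Pi')$ be the absolute value of the determinant formed from orthonormal bases of $\Pi$ and $\Pi'$. Let $\pi_\Pi$ denote the orthogonal projection onto $\Pi$. We need the following case of~\cite[Theorem~1]{He}.

\begin{fact}\label{fact:He}
Given $0<a<4$ and $\kappa_1>0$, there is $\eps_1>0$ such that the following holds for all small $\delta$. Let $\mathcal A$ be a subset of the unit ball of $\R^4$ and let $\mathfrak m$ be a probability measure on two-dimensional subspaces. Suppose that $\cN(\mathcal A,\delta)\ge\delta^{-a+\eps_1}$, and that for every $r\ge\delta$, every ball $B_r$ of radius $r$ and every $\Pi'$,
\[
\cN(\mathcal A\cap B_r,\delta)\le\delta^{-\eps_1}r^{\kappa_1}\cN(\mathcal A,\delta)\,,\qquad\mathfrak m\{\Pi : d_\angle(\Pi,\Pi')\le r\}\le\delta^{-\eps_1}r^{\kappa_1}\,.
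\]
Then for all $\Pi$ outside a set of $\mathfrak m$-measure at most $\delta^{\eps_1}$, every $\mathcal A'\subset\mathcal A$ with $\cN(\mathcal A',\delta)\ge\delta^{\eps_1}\cN(\mathcal A,\delta)$ satisfies $\cN(\pi_\Pi\mathcal A',\delta)\ge\delta^{-a/2-\eps_1}$.
\end{fact}

\begin{lemma}\label{lem:incidence}
Given $b\in(0,2)$, $\kappa\in(0,1]$ and $R'>0$, the following holds for every small enough $\eps>0$ and all $\delta<\delta_0(b,\kappa,R',\eps)$. Let $\cJ$ be a finite non-empty set, and for $i\in\cJ$ let $a_i\in\C$ with $|a_i|\le R'$ and let $X_i\subset\C$. Suppose that
\begin{align}
\#\{i\in\cJ : \dist(a_i,\Gamma)\le r\}&\le\delta^{-\eps}r^\kappa|\cJ|\,,\label{eq:inc1}\\
\cN(X_i\cap\D(x,r),\delta)&\le\delta^{-\eps}(r/\delta)^b\label{eq:inc2}
\end{align}
for all $r\ge\delta$, all circles $\Gamma$, all $x\in\C$ and all $i$. Then the set
\[
\mathcal A=\big\{(p,t)\in\overline\D\times\overline\D \,:\, p-a_it\in X_i\text{ for at least }\delta^\eps|\cJ|\text{ indices }i\big\}
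\]
satisfies $\cN(\mathcal A,\delta)\le\delta^{-2b+\eps}$.
\end{lemma}
\begin{proof}
Let $\eps_1$ be given by Fact~\ref{fact:He} for $a=2b$ and $\kappa_1=\min\{2b,\kappa/4\}$, and let $\eps<\kappa\min\{\eps_1,1\}/20$. Suppose that the conclusion fails, and replace $\mathcal A$ by a maximal $\delta$-separated subset. Put $\mathcal A_i=\{(p,t)\in\mathcal A:p-a_it\in X_i\}$. We check the hypotheses of Fact~\ref{fact:He}, ignoring a harmless rescaling by $1/2$.

Let $\tau=\delta^{3\eps/\kappa}$. By~\eqref{eq:inc1}, for each $i$ at most $\delta^{2\eps}|\cJ|$ indices $j$ have $|a_i-a_j|<\tau$. So each point of $\mathcal A$ lies in $\mathcal A_i\cap\mathcal A_j$ for at least $\frac12\delta^{2\eps}|\cJ|^2$ pairs with $|a_i-a_j|\ge\tau$. For such a pair, knowing $p-a_it$ and $p-a_jt$ to within $\delta$ determines $(p,t)$ to within $C\delta/\tau$. Double counting and~\eqref{eq:inc2} give
\[
|\mathcal A\cap B_r|\le C\delta^{-4\eps}\tau^{-4}(r/\delta)^{2b}\le C\delta^{-17\eps/\kappa}r^{2b}|\mathcal A|\,.
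\]
This is the required condition on $\mathcal A$, which is trivial for $r>1$.

Let $\Pi_a\subset\C^2$ be the orthogonal complement of $\C\cdot(a,1)$. Up to an isometry of the image and a bounded factor, $\pi_{\Pi_a}$ is the map $(p,t)\mapsto p-at$. Let $\mathfrak m$ be the law of $\Pi_{a_i}$ for a uniform $i\in\cJ$. If $\Pi'$ has a real orthonormal basis $(p_1,t_1),(p_2,t_2)$, then
\[
(1+|a|^2)\,d_\angle(\Pi_a,\Pi')=\big|\Im\big(\overline{(p_1\bar a+t_1)}\,(p_2\bar a+t_2)\big)\big|=\big|c_2|a|^2+\Re(c_1a)+c_0\big|
\]
for some $c_0,c_2\in\R$ and $c_1\in\C$. This does not vanish identically, since $\Pi'$ meets at most a real one-parameter family of complex lines non-trivially. By compactness, $\max_j|c_j|$ is bounded below uniformly in $\Pi'$.

For small $r$, consider the set of $|a|\le R'$ with $d_\angle(\Pi_a,\Pi')\le r$. If $|c_2|\ge r^{1/2}$, completing the square shows that it lies within $Cr^{1/4}$ of a circle. Otherwise $|\Re(c_1a)+c_0|\le Cr^{1/2}$ on this set, so it is empty or lies within $Cr^{1/2}$ of a line. By~\eqref{eq:inc1}, its measure is at most $C\delta^{-\eps}r^{\kappa/4}$ in both cases.

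Fact~\ref{fact:He} now applies. The average of $|\mathcal A_i|$ is at least $\delta^\eps|\mathcal A|$, so $|\mathcal A_i|\ge\frac12\delta^\eps|\mathcal A|$ for a proportion at least $\frac12\delta^\eps>\delta^{\eps_1}$ of the indices. For one of them, the image of $\mathcal A_i$ under $(p,t)\mapsto p-a_it$ meets at least $c\delta^{-b-\eps_1}$ squares of the $\delta$-grid. This image lies in a bounded part of $X_i$, contradicting~\eqref{eq:inc2}.
\end{proof}

\subsection*{The set of large increments}
Fix $\varphi$ as in Lemma~\ref{lem:LLT}. The function $h_z=L_z\varphi-\varphi$ is smooth in both variables, is supported in $B$, and has integral zero. Put
\[
u_n(z,x)=\sum_{w\in W^n}h_z(y_w(z,x))=M^n\big(L_z^{n+1}\varphi-L_z^n\varphi\big)(x)\,.
\]
Trivially $|u_n|\le CN_n$. We measure the set where this bound is nearly attained by defining
\[
X_n(z,\eta)=\big\{x : |u_n(z,x)|\ge\delta_n^\eta\Lambda^n\big\}\subset B\,,\qquad\beta(z)=\lim_{\eta\downarrow0}\limsup_{n\to\infty}\frac{\log\cN(X_n(z,\eta),\delta_n)}{\log(1/\delta_n)}\,,
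\]
with $\log0=-\infty$. Each $N_n$ is upper semicontinuous in $z$, so $\Lambda$ and $\beta$ are Borel functions. We will show in turn that, almost everywhere, $\beta<2$, that $\beta\le0$, and that $X_n(z,\eta)$ is eventually empty for some $\eta>0$.

Call a compact set $E\subset V$ \emph{uniform} if $\Lambda$ is continuous on $E$ and $N_n^{1/n}\to\Lambda$ uniformly on $E$. By the theorems of Egorov and Lusin, every Borel subset of $V$ of positive area contains a uniform set of positive area. When working on a uniform set with words of at most $T$ blocks, we write $a\lessapprox b$ if $a\le e^{o(T)}b$, uniformly in all other variables. Thus $N_j\lessapprox\Lambda^j$ for $j\le T$, and the bound in Lemma~\ref{lem:slopes} is $\lessapprox A^2r^\kappa\Lambda^n$. If $z,z_0\in E$ are at distance $o(1)$, then $\Lambda^j$ and $\delta_j$ change by a factor $e^{o(T)}$ between them.

We record three simple tools. First, Taylor's formula gives, for $w\in W^n$ and $|z-z_0|\le C/n$,
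\begin{equation}\label{eq:taylor}
y_w(z,x)=\big(1+O(n|z-z_0|)\big)\,\frac{x-P_w(z_0)-(z-z_0)P_w'(z_0)+O(|z-z_0|^2)}{\lambda(z_0)^n}\,.
\end{equation}
If $|z-z_0|+|x-x_0|\le\delta_n(z_0)$, then only $O(N_n(z_0))$ words contribute to $u_n(z,x)$ or to $u_n(z_0,x_0)$, and therefore
\begin{equation}\label{eq:lip}
|u_n(z,x)-u_n(z_0,x_0)|\le CN_n(z_0)\,\frac{|z-z_0|+|x-x_0|}{\delta_n(z_0)}\,.
\end{equation}

\begin{claim}\label{claim:propagate}
Let $E$ be uniform, let $\eta>0$, and let $T=n+m$ be large. If $z\in E$ and $x\in X_T(z,\eta)$, then at least $\delta_T^{2\eta}\Lambda^n$ words $w\in W^n$ satisfy $|u_m(z,y_w(z,x))|\ge\delta_T^{2\eta}\Lambda^m$.
\end{claim}
\begin{proof}
The sum $u_T(z,x)=\sum_{w\in W^n}u_m(z,y_w(z,x))$ has at most $N_n$ non-zero terms, each of modulus at most $CN_m$. If the claim failed we would get $|u_T(z,x)|\lessapprox\delta_T^{2\eta}\Lambda^T$, so $x$ would not lie in $X_T(z,\eta)$.
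\end{proof}

\begin{claim}\label{claim:average}
Let $g_n\ge0$ be Borel functions on a compact set $E$, and let $c>0$. Suppose that, for all large $n$, each point of $E$ is the center of a disk of radius at most $1$ on which $g_n\mathbf 1_E$ has mean at most $e^{-cn}$. Then for almost every $z\in E$ we have $g_n(z)\le1$ for all large $n$.
\end{claim}
\begin{proof}
Besicovitch's covering theorem gives $\int_Eg_n\le Ce^{-cn}$ for large $n$, and this is summable.
\end{proof}

\begin{lemma}\label{lem:below2}
For almost every $z\in V$ we have $\beta(z)\le2-\kappa/8$.
\end{lemma}
\begin{proof}
Let $E$ be uniform. The function $H_z(q)=\int h_z(y)h_z(y+q)\,dy$ is smooth, is supported in $2B$, and has integral zero. We have
\[
\int|u_n(z,x)|^2\,dx=\delta_n^2\sum_{w,w'\in W^n}H_z\Big(\frac{P_w(z)-P_{w'}(z)}{\lambda^n}\Big)\,.
\]
Fix $z_0\in E$, write $\delta=\delta_n(z_0)$, and let $z=z_0+\delta^{3/4}t$ with $|t|\le2$. For a pair $w,w'$ put
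\[
q_0=\frac{P_w(z_0)-P_{w'}(z_0)}{\lambda(z_0)^n}=y_{w'}\big(z_0,P_w(z_0)\big)\,,\qquad q_1=\delta^{3/4}\,\frac{P_w'(z_0)-P_{w'}'(z_0)}{\lambda(z_0)^n}\,.
\]
Expanding as in~\eqref{eq:taylor}, we see that the corresponding summand equals
\[
H_{z_0}(q_0+q_1t)+O(\delta^{1/2})\mathbf 1_{\{|q_0+q_1t|\le C\}}\,.
\]
We integrate this against a fixed smooth function $\chi(t)\ge0$, which is supported in $2\D$ and equals $1$ on $\D$. Let $A\ge1$ be the least power of two with $|q_1|\le A$, and note that $A\le C\delta^{-1/4}$. The integral vanishes unless $|q_0|\le CA$. The first term lives on a disk of radius $O(1/A)$ and, if $q_1\neq0$, has integral zero. So it contributes $O(A^{-3})$. The second contributes $O(\delta^{1/2}A^{-2})$, which is also $O(A^{-3})$.

For fixed $w$ and $A$, we apply Lemma~\ref{lem:slopes} to a line through $P_w'(z_0)$. It shows that the number of contributing $w'$ is
\[
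\lessapprox A^2(A\delta^{1/4})^\kappa\Lambda^n\le A^3\delta^{\kappa/4}\Lambda^n\,.
\]
There are $O(n)$ values of $A$, and $\delta^2|W|^n=M^n\le\Lambda^n$. So the mean of $\int|u_n(z,x)|^2dx$ over $z\in\D(z_0,\delta^{3/4})$ is $\lessapprox\delta^{\kappa/4}\Lambda(z_0)^{2n}$. By Claim~\ref{claim:average}, for almost every $z\in E$ and all large $n$,
\[
\int|u_n(z,x)|^2\,dx\le\delta_n^{\kappa/8}\Lambda^{2n}\,.
\]
By~\eqref{eq:lip}, we have $|u_n|\ge\frac12\delta_n^\eta\Lambda^n$ within distance $\delta_n^{1+2\eta}$ of $X_n(z,\eta)$ when $n$ is large. Hence $\cN(X_n(z,\eta),\delta_n)\,\delta_n^{2+6\eta}\le C\delta_n^{\kappa/8}$, and we let $\eta\to0$.
\end{proof}

\noindent
In the next proof we pass from a scale $\delta$ to a scale close to $\delta^2$. The trivial bound $\delta^{-2b}$ in Lemma~\ref{lem:incidence} would only reproduce the exponent $\beta$, so the gain in that lemma rules out every intermediate value.

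\begin{lemma}\label{lem:zero}
For almost every $z\in V$ we have $\beta(z)\le0$.
\end{lemma}
\begin{proof}
Suppose not. By Lemma~\ref{lem:below2}, the essential range of $\beta$ contains some $b\in(0,2)$. Take $\eps<b$ as in Lemma~\ref{lem:incidence}, with $R'=R^2$. There are a uniform set $E$ of positive area and constants $\eta_0,C>0$ such that, for all $z\in E$,
\begin{equation}\label{eq:hyp}
\beta(z)>b-\eps/4\qquad\text{and}\qquad\cN(X_j(z,\eta_0),\delta_j)\le C\delta_j^{-b-\eps/2}\ \text{ for all }j\ge0\,.
\end{equation}
Fix $\eta>0$ with $\eta\le\min\{\eps/20,\eps\eta_0/6\}$.

\smallskip\noindent
\underline{Step I: a local bound.} We show that for $z\in E$, large $m$, $x\in\C$ and $r\ge\delta_m$,
\begin{equation}\label{eq:local}
\cN\big(X_m(z,\eta)\cap\D(x,r),\delta_m\big)\le C\delta_m^{-3\eps/4}(r/\delta_m)^b\,.
\end{equation}
Since $X_m(z,\eta)\subset B$, it suffices to treat $r=\delta_j$ with $0\le j\le m$. If $m-j\le\eps m/3$, the trivial bound $C(r/\delta_m)^2$ is enough.

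Otherwise $\delta_m^{2\eta}\ge\delta_{m-j}^{\eta_0}$. By Claim~\ref{claim:propagate}, each point of $X_m(z,\eta)$ then lies in at least $\delta_m^{2\eta}\Lambda^j$ of the sets $P_w(z)+\lambda^jX_{m-j}(z,\eta_0)$, $w\in W^j$. Only $O(N_j)$ of these sets meet $\D(x,r)$, and by~\eqref{eq:hyp} each meets $O(\delta_{m-j}^{-b-\eps/2})$ squares of the $\delta_m$-grid. So the left-hand side of~\eqref{eq:local} is $\lessapprox\delta_m^{-2\eta-\eps/2}(r/\delta_m)^b$, which proves~\eqref{eq:local}.

\smallskip\noindent
\underline{Step II: reduction to incidences.} Put $\theta=\eps/10$. Given a large $T$, let $m=\lfloor T/(2+\theta)\rfloor$ and $n=T-m$. Fix $z_0\in E$ and $x_0\in B$, and write $\delta=\delta_m(z_0)$ and $\Delta=\delta_n(z_0)$. Then $\Delta$ is comparable to $\delta^{1+\theta}$. We use the coordinates
\[
x=x_0+\lambda(z_0)^np\,,\qquad z=z_0+\lambda(z_0)^nt\,,\qquad|p|,|t|\le1\,.
\]
Let $\cJ=\{w\in W^n:|y_w(z_0,x_0)|\le A\}$, where $A$ is a large constant, so that $|\cJ|\lessapprox\Lambda^n$. By~\eqref{eq:taylor}, $\cJ$ contains every $w$ with $y_w(z,x)\in B$, and for $w\in\cJ$ we have
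\begin{equation}\label{eq:lines}
y_w(z,x)=y_w(z_0,x_0)+p-P_w'(z_0)\,t+O(n\Delta)\,.
\end{equation}

Let $\mathcal B$ be the set of $(p,t)$ for which $z\in E$ and $x\in X_T(z,\eta/10)$, and let $(p,t)\in\mathcal B$. As $T\le3m$, Claim~\ref{claim:propagate} provides at least $\delta^{0.7\eta}\Lambda(z_0)^n$ words $w\in\cJ$ with $|u_m(z,y_w(z,x))|\ge\delta^{0.7\eta}\Lambda(z_0)^m$. By~\eqref{eq:lip}, replacing the first argument $z$ by $z_0$ and dropping the error term in~\eqref{eq:lines} changes this value by $\lessapprox\delta^\theta\Lambda^m$. Since $\theta\ge2\eta$, these words satisfy
\[
p-P_w'(z_0)\,t\in X_m(z_0,\eta)-y_w(z_0,x_0)\,,
\]
and they make up a proportion at least $\delta^\eps$ of $\cJ$.

We apply Lemma~\ref{lem:incidence} with the slopes $P_w'(z_0)$ and the sets $X_m(z_0,\eta)-y_w(z_0,x_0)$. Condition~\eqref{eq:inc2} follows from~\eqref{eq:local}. If $\mathcal B$ is non-empty then $|\cJ|\ge\delta^{0.7\eta}\Lambda(z_0)^n$, and so~\eqref{eq:inc1} follows from Lemma~\ref{lem:slopes}, which applies because $\delta\ge n\Delta$. We conclude that
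\[
\cN(\mathcal B,\delta)\le\delta^{-2b+\eps}\,.
\]

\smallskip\noindent
\underline{Step III: averaging over the parameter.} For a given $t$ with $z\in E$, the number
\[
\cN\big(X_T(z,\eta/10)\cap\D(x_0,\Delta),\delta_T(z)\big)
\]
is at most a constant times the number of $\delta$-cubes which meet $\mathcal B$ and lie over $t$. The latter has mean at most $C\delta^{2-2b+\eps}$ over $t\in\D$. We sum over $O(\Delta^{-2})$ disks $\D(x_0,\Delta)$ which cover $B$. It follows that the mean of $\cN(X_T(z,\eta/10),\delta_T(z))\mathbf 1_E(z)$ over $\D(z_0,\Delta)$ is at most
\[
C\delta^{-2b+\eps-2\theta}=C(\delta^2)^{-(b-2\eps/5)}\le C\delta_T(z_0)^{-(b-2\eps/5)}\,.
\]
Claim~\ref{claim:average}, applied to $g_T=\delta_T^{\,b-\eps/3}\,\cN(X_T(\cdot,\eta/10),\delta_T)$, now shows that $\beta\le b-\eps/3$ almost everywhere on $E$. This contradicts~\eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LLT}]
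We first note that there is $K\ge2$ such that, for almost every $z\in V$ and all large $n$,
\begin{equation}\label{eq:sep}
|P_w(z)-P_{w'}(z)|\ge\delta_n^K\qquad\text{for all distinct }w,w'\in W^n\,.
\end{equation}
Indeed, $P_w-P_{w'}=2z^jQ$, where $j<\ell n$ and $Q$ has coefficients in $\{-1,0,1\}$ with $Q(0)\neq0$. On the disk of radius $(1+\rho)/2$, the polynomial $Q$ is a Blaschke product times a function without zeros. The degree of the first factor is bounded, by Jensen's formula. The second is bounded below on $V$, by Harnack's inequality. So the area of $\{z\in V:|Q(z)|<t\}$ is at most $Ct^c$, uniformly in $Q$. There are at most $4^{\ell n}$ pairs, and~\eqref{eq:sep} follows from the Borel--Cantelli lemma.

Almost every $z\in V$ therefore satisfies both~\eqref{eq:sep} and $\beta(z)\le0$. Fix such a $z$, and note that $\{z\}$ is a uniform set. Given a large $T$, put $n=\lfloor T/K\rfloor$ and $m=T-n\ge T/2$. By~\eqref{eq:sep}, for every $x$ the points $y_w(z,x)$, $w\in W^n$, are $\delta_m$-separated. If $X_T(z,\eta)$ is non-empty, then Claim~\ref{claim:propagate} and the bound $\Lambda\ge2$ give
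\[
\cN(X_m(z,4\eta),\delta_m)\ge c\,\delta_T^{2\eta}\,2^n\,.
\]
For small $\eta$ and large $T$ the right-hand side exceeds $2^{n/2}$, while the left-hand side is less than $2^{n/2}$ because $\beta(z)\le0$. So there is $\eta>0$ for which $X_T(z,\eta)$ is empty for all large $T$. In other words,
\begin{equation}\label{eq:increments}
\|L_z^{T+1}\varphi-L_z^T\varphi\|_\infty\le\big(|\lambda|^\eta\Lambda/M\big)^T\qquad\text{for all large }T\,.
\end{equation}

Finally, $\varphi$ is bounded below on some disk, and finitely many translates of that disk cover $B$. Hence $\|L_z^T\varphi\|_\infty\ge cM^{-T}N_T\ge c(\Lambda/M)^T$. If we had $\Lambda>M$, then summing~\eqref{eq:increments} would give $\|L_z^T\varphi\|_\infty=o((\Lambda/M)^T)$, a contradiction. Thus $\Lambda=M$, and~\eqref{eq:increments} shows that $L_z^T\varphi$ converges uniformly.
\end{proof}

\end{document}
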